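# Log-Sobolev constants of the interchange and exclusion processes on every graph, and cutoff on tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to universal factors, the log-Sobolev constant of every multi-species symmetric exclusion process on every finite connected weighted graph. In particular, the log-Sobolev constant of the interchange process is comparable to that of a single particle. This is a log-Sobolev analogue of Aldous' spectral gap conjecture. On tori and boxes of any fixed dimension we find the asymptotically sharp constant, which is half the spectral gap. As a consequence, the interchange process on these graphs has cutoff in every fixed dimension.

## 1. Introduction

Frank and Ivanisvili [FI] proved that the log-Sobolev constant of a cycle of length at least four is half its spectral gap. This completed work of Chen and Sheu [CS] on a question going back to Diaconis and Saloff-Coste [DS]. By tensorization, a one-particle constant also holds for any number of independent particles. We show that it survives a hard-core interaction. On every graph it does so up to a universal factor, and on large tori it does so with asymptotically no loss.

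### Setting

Let $G$ be a connected weighted graph on a set $V$ of $n\ge2$ vertices, with symmetric rates $r_{xy}\ge0$. Write $\langle\cdot\rangle$ for the uniform average on $V$, and put

$$\mathcal Lg(x)=\sum_y r_{xy}(g(x)-g(y)),\qquad P_t=e^{-t\mathcal L},\qquad \mathcal E(g)=\langle g\,\mathcal Lg\rangle .$$

Let $\lambda$ be the spectral gap of $\mathcal L$. Let $\alpha=\inf\mathcal E(g)/\operatorname{Ent}(g^2)$ be its log-Sobolev constant, where $\operatorname{Ent}(h)=\langle h\log h\rangle-\langle h\rangle\log\langle h\rangle$.

Let $\kappa=(\kappa_1,\kappa_2,\dots)$ be a list of at least two positive integers with sum $n$. Let $\mu$ be the uniform measure on the colourings $\omega$ of $V$ in which colour $i$ occurs $\kappa_i$ times. The *$\kappa$-exclusion process* swaps the colours at each pair $\{x,y\}$ at rate $r_{xy}$, producing $\omega^{xy}$. Its Dirichlet form and log-Sobolev constant are

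$$\mathcal D(f)=\frac14\sum_{x,y}r_{xy}\Delta_f(x,y),\qquad \Delta_f(x,y)=\mu\big[(f(\omega^{xy})-f(\omega))^2\big],\qquad \alpha_\kappa=\inf_f\frac{\mathcal D(f)}{\operatorname{Ent}_\mu(f^2)} .$$

The case $\kappa=(k,n-k)$ is simple exclusion with $k$ particles, and $\alpha_{(1,n-1)}=\alpha$. The case $\kappa=(1,\dots,1)$ is the *interchange process*, whose constant we call $\alpha_{\rm IP}$.

Merging colours can only increase $\alpha_\kappa$. If $\mathcal L\varphi=\lambda\varphi$, then $\sum_{x:\omega_x=1}\varphi(x)$ is an eigenfunction of the $\kappa$-exclusion process with the same eigenvalue. A log-Sobolev constant is at most half the gap [DS], so

$$\alpha_{\rm IP}\le\alpha_\kappa\le\lambda/2. \tag{1}$$

### Results

For nonempty $A\subset V$, let $\lambda(A)$ be the minimum of $\mathcal E(g)/\langle g^2\rangle$ over nonzero $g$ supported in $A$. For $1\le k\le n/2$ define the one-particle quantity

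$$\beta_k=\min_{1\le|A|\le n/2}\ \frac{\lambda(A)}{\log\big(n/\max(|A|,k)\big)} .$$

**Theorem A.** *There are universal constants $c,C>0$ such that, for every connected weighted graph and every $\kappa$, with $k=\min_i\kappa_i$,*

$$c\,\beta_k\le\alpha_\kappa\le C\,\beta_k .$$

*In particular, for a universal $c'>0$,*

$$c'\,\alpha\le\alpha_{\rm IP}\le\alpha. \tag{2}$$

To get (2), apply the first statement to $(1,\dots,1)$ and to $(1,n-1)$, and use (1).

**Theorem B.** *Fix $d\ge1$. Let $G$ be the torus $\mathbb Z_L^d$ or the box $\{0,\dots,L-1\}^d$, with unit rates on nearest-neighbour edges. As $L\to\infty$, uniformly in $\kappa$,*

$$\alpha_\kappa=(1-o(1))\,\lambda/2 .$$

**Corollary C.** *On these graphs the interchange process has cutoff at*

$$t_*=\frac{\log n}{2\lambda}\sim\frac{d\,L^2\log L}{8\pi^2}\ \ \text{(torus)},\qquad t_*\sim\frac{d\,L^2\log L}{2\pi^2}\ \ \text{(box)} .$$

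*For each fixed $\epsilon\in(0,1)$, the total variation distance to equilibrium tends to $1$ at time $(1-\epsilon)t_*$. The $L^2$ distance, and hence the total variation distance, tends to $0$ at time $(1+\epsilon)t_*$.*

### Previous results and what is new

Caputo, Liggett and Richthammer [CLR] proved Aldous' conjecture that the interchange process has spectral gap $\lambda$. The log-Sobolev constant was much less understood.

* **One particle.** The equivalence $\alpha\asymp\beta_1$ is known [GMT, HP].
* **Complete graphs.** The order of $\alpha_\kappa$ was found for random transpositions in [DS, LY], for two colours by Lee and Yau [LY], and for all $\kappa$ by Salez [Sa].
* **Boxes and products.** The order $L^{-2}$ for exclusion on boxes of fixed dimension is classical [Y, LY]. See [De] for the interchange process on a path. Hermon and Salez [HS] found the order for exclusion at densities bounded away from $0$ and $1$ on products of graphs of fixed size.
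* **General graphs.** The available approach is comparison with the complete graph, due to Alon and Kozma [AK] and developed in [HS]. Recently Alon [A] obtained spectral comparisons and mixing bounds in terms of $\lambda$ on arbitrary weighted graphs. Even an optimal comparison with the complete graph, combined with [Sa], yields only $\alpha_\kappa\ge c\lambda/\log(n/k)$. This has the right order when $k\asymp n$. For the interchange process it can miss a factor $\log n$, as it does on the hypercube.
* **Cutoff.** Cutoff for the interchange process was proved on the path by Lacoin [La], on the cycle by Defant [De], and on paths with inhomogeneous rates by Tang and Yang [TY]. For cutoff of the unlabelled exclusion process, see Hermon, Kozma and Salez [HKS].

Bristiel and Caputo [BC] asked when the one-particle and many-particle values of a closely related entropy constant agree. They proposed paths and boxes as candidates and pointed out the relevance to cutoff.

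To our knowledge, Theorem A, the comparison (2), Theorem B, and Corollary C for $d\ge2$ are new. Together with [FI], (2) also gives

$$c'\big(1-\cos\tfrac{2\pi}L\big)\le\alpha_\kappa\le1-\cos\tfrac{2\pi}L\qquad\text{on }\mathbb Z_L^d,$$

for all $L\ge4$, all $d$ and all $\kappa$.

### Method

We reveal the vertices in random order, as in the martingale method of [LY]. The unrevealed vertices form a random set. The main step for Theorem A is to show that a random set of density $\rho$ inherits the one-particle inequality at an average cost $\log(2/\rho)$, which is integrable in $\rho$.

That argument charges each swap to both particles involved, and so loses a factor $2$. For Theorem B we recover this factor by showing that the labels at two typical unrevealed vertices are almost independent.

In Sections 2–5, $c$ and $C$ are universal positive constants that may change from line to line.

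## 2. Tools

For nonnegative vectors put $\mathsf H(p,q)=\sum_i(\sqrt{p(i)}-\sqrt{q(i)})^2$. Then $\sqrt{\mathsf H}$ is a metric, $\mathsf H$ is jointly convex, and applying the same Markov kernel to both arguments does not increase $\mathsf H$. If $f\ge0$ and $\nu=f^2\mu$, then $\Delta_f(x,y)=\mathsf H(\nu,\nu^{xy})$, where $\nu^{xy}$ is the image of $\nu$ under the swap.

### The octopus inequality

By [CLR, Theorem 2.3], for $z\in V$ and numbers $a_x\ge0$,

$$\sum_{\{x,y\}\subset V\setminus\{z\}}a_xa_y\Delta_f(x,y)\le\Big(\sum_{x\ne z}a_x\Big)\sum_{x\ne z}a_x\Delta_f(z,x). \tag{3}$$

This is stated there for permutations. It holds for colourings by lifting $f$. The doubling argument in part (b) below is from [AK, HS].

**Lemma 1.**

(a) *$\sqrt{\Delta_f}$ satisfies the triangle inequality.*

(b) *$\sum_{x,y}P_t(x,y)\Delta_f(x,y)\le4t\,\mathcal D(f)$ for all $t\ge0$.*

(c) *$\Sigma(f):=\sum_{x,y}\Delta_f(x,y)\le C\lambda^{-1}n\log n\;\mathcal D(f)$.*

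*Proof.* (a) With two nonzero weights $a,b$, (3) gives $\Delta_f(x,y)\le(1+\frac ab)\Delta_f(z,x)+(1+\frac ba)\Delta_f(z,y)$. Optimize over $a/b$.

(b) Let $K$ be a symmetric stochastic matrix. Apply (3) with $a_x=K(z,x)$ and add the terms in which $x=z$ or $y=z$. This gives

$$\sum_{x,y}K(z,x)K(z,y)\Delta_f(x,y)\le2\sum_xK(z,x)\Delta_f(z,x).$$

Summing over $z$ gives $\sum_{x,y}K^2(x,y)\Delta_f(x,y)\le2\sum_{x,y}K(x,y)\Delta_f(x,y)$. Iterate this $j$ times, starting from $K=I-2^{-j}t\mathcal L$, and let $j\to\infty$.

(c) At $t=\lambda^{-1}\log(2n)$ we have $P_t(x,y)\ge\frac1n-e^{-\lambda t}=\frac1{2n}$. Apply (b). ∎

### Entropy as a square

For $u\ge0$ put $\psi(u)=\operatorname{sgn}(u-1)\sqrt{u^2\log u^2-u^2+1}$. On any probability space, for nonzero $g\ge0$,

$$\operatorname{Ent}(g^2)=\min_{b>0}\ \mathbb E\big[b^2\psi(g/b)^2\big],\qquad\text{with the minimum at }b^2=\mathbb Eg^2. \tag{4}$$

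The function $\psi'(u)^2=4u^2\log^2u/\psi(u)^2$ extends continuously to $[0,\infty)$ and is asymptotic to $2\log u$ at infinity. Hence, for $U\ge1$,

$$(\psi(u)-\psi(v))^2\le C\log(2U)\,(u-v)^2\qquad(0\le u,v\le U). \tag{5}$$

A subscript $S$ will refer to the uniform measure on $S\subset V$. Taking $b=\langle g\rangle_S$ in (4), and using $\psi(1)=0$ and $g/b\le n$, we get

$$\operatorname{Ent}_S(g^2)\le C\log n\;\operatorname{Var}_S(g). \tag{6}$$

### Revealing the vertices

To bound $\alpha_\kappa$ from below it suffices to consider $f>0$ with $\mu(f^2)=1$. Put $\nu=f^2\mu$.

Fix a nonempty $S\subset V$ and condition on the colours outside $S$. For $x\in S$, let $p_x$ be the conditional law of $\omega_x$ under $\nu$. The average $\bar p=|S|^{-1}\sum_{x\in S}p_x$ is the vector of proportions of the colours remaining in $S$. It is therefore also the conditional law of $\omega_x$ under $\mu$. Write $\mathrm{KL}$ for relative entropy and define

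$$I(S)=\mathbb E_\nu\,\frac1{|S|}\sum_{x\in S}\mathrm{KL}(p_x\|\bar p)=\mathbb E_\nu\sum_i\operatorname{Ent}_S\big(x\mapsto p_x(i)\big),\qquad I(\emptyset)=0 .$$

Let $I_m$ be the average of $I(S)$ over all sets of size $m$. The chain rule for relative entropy, averaged over all orderings of $V$, gives

$$\operatorname{Ent}_\mu(f^2)=\sum_{m=1}^nI_m. \tag{7}$$

Let $\zeta$ denote the event that the colours outside $S$ take given values. For $x,y\in S$ we have $\nu(\zeta)p_y(i)=\mu[f(\omega^{xy})^2\mathbf 1_{\zeta,\,\omega_x=i}]$. The triangle inequality in $L^2(\mu)$ therefore gives

$$\nu(\zeta)\Big(\sqrt{p_x(i)}-\sqrt{p_y(i)}\Big)^2\le\mu\Big[(f(\omega)-f(\omega^{xy}))^2\,\mathbf 1_{\zeta,\,\omega_x=i}\Big]. \tag{8}$$

Summing over $\zeta$ and $i$,

$$\mathbb E_\nu\mathsf H(p_x,p_y)\le\Delta_f(x,y). \tag{9}$$

By (6) and (9), $I(S)\le C\log n\,|S|^{-2}\sum_{x,y\in S}\Delta_f(x,y)$. Two distinct vertices lie in a uniform $m$-set with probability at most $m^2/n^2$. We obtain the crude bounds

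$$I(S)\le C\log n\;\Sigma(f),\qquad I_m\le Cn^{-2}\log n\;\Sigma(f). \tag{10}$$

## 3. One-particle estimates

Fix $k\le n/2$ and put

$$\ell=\log(n/k)\ge\log2,\qquad\beta=\beta_k,\qquad\tau=\frac1{\beta\ell}.$$

By the definition of $\beta$,

$$\lambda(A)\ge\beta\min\big(\log(n/|A|),\ell\big)\qquad(1\le|A|\le n/2). \tag{11}$$

We also have

$$\lambda/2\le\min_{1\le|A|\le n/2}\lambda(A)\le\lambda,\qquad\text{and so}\qquad\beta\le\lambda/\log2. \tag{12}$$

The lower bound holds because $\operatorname{Var}(g)\ge\frac12\langle g^2\rangle$ when $g$ is supported on at most half of $V$. For the upper bound, take a gap eigenfunction $\varphi$ that is positive on at most half of $V$. Then $\mathcal E(\varphi_+)\le\langle\varphi_+\mathcal L\varphi\rangle=\lambda\langle\varphi_+^2\rangle$.

The next lemma uses standard truncation and Nash arguments; compare [BCLS, GMT].

**Lemma 2.**

(a) *If $R\ge1$, $g\ge0$, $g^2\le R\langle g^2\rangle$ and $t\ge\tau$, then*

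$$\operatorname{Ent}(g^2)\le C(\ell+\log R)\,\langle g\,(I-P_t)g\rangle .$$

(b) *For all $t\ge0$ and $x,y\in V$, we have $P_t(x,y)\le\max\big(e^{-t/(4\tau)},\,8/\sqrt n\big)$.*

*Proof.* (a) Normalize $\langle g^2\rangle=1$. We first prove

$$\operatorname{Ent}(g^2)\le C\tau(\ell+\log R)\,\mathcal E(g). \tag{13}$$

By (5) and (12), the set $\{g\le4\}$ contributes to $\operatorname{Ent}(g^2)=\langle\psi(g)^2\rangle$ at most

$$C\langle(g-1)^2\rangle\le C\operatorname{Var}(g)\le C\mathcal E(g)/\beta .$$

For $j\ge1$ put $g_j=\min((g-2^j)_+,2^j)$. Then $\sum_j\mathcal E(g_j)\le\mathcal E(g)$, and $g_j$ is supported on at most $4^{-j}n$ vertices. By (11),

$$\mathcal E(g_j)\ge\beta\min(j\log4,\ell)\,4^j\langle\mathbf 1_{g>2^{j+1}}\rangle .$$

On $\{2^{j+1}<g\le2^{j+2}\}$ we have $\psi(g)^2\le Cj4^j$. This set is empty unless $4^j\le R$, and in that case $j\log4\le(1+\ell^{-1}\log R)\min(j\log4,\ell)$. Summing over $j$ proves (13).

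Now put $h=P_tg$ and $b^2=\langle h^2\rangle\ge\langle g\rangle^2\ge1/R$. Both $g/b$ and $h/b$ take values in $[0,R]$. By (4) and (5),

$$\operatorname{Ent}(g^2)\le2\operatorname{Ent}(h^2)+C\log(2R)\,\langle(g-h)^2\rangle .$$

Apply (13) to $h$, with $R^2$ in place of $R$. Both $t\mathcal E(h)$ and $\langle(g-h)^2\rangle$ are at most $\langle g(I-P_t)g\rangle$, because $se^{-2s}$ and $(1-e^{-s})^2$ are at most $1-e^{-s}$ for $s\ge0$. Since $t\ge\tau$, this proves (a).

(b) Put $v=P_t(x,\cdot)$ and $Y(t)=\sum_yv(y)^2=P_{2t}(x,x)$. The function $h=(v-Y/4)_+$ is supported on a set $A$ of size at most $4/Y$, and $\sum_yh(y)^2\ge Y/2$.

While $Y\ge8/\sqrt n$ we have $|A|\le\sqrt n/2$, so (11) gives $\lambda(A)\ge\beta\ell/2$. Hence

$$Y'=-2n\mathcal E(v)\le-2n\mathcal E(h)\le-Y/(2\tau).$$

Since $Y(0)=1$ and $Y$ is nonincreasing, the claim follows for $x=y$. In general, $P_t(x,y)^2\le P_t(x,x)P_t(y,y)$. ∎

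## 4. The lower bound in Theorem A

Let $k=\min_i\kappa_i$. Under $\mathbb P_\rho$, let $S$ contain each vertex independently with probability $\rho$. Since $\int_0^1\mathbb P_\rho(|S|=m)\,d\rho=1/(n+1)$, formula (7) becomes

$$\operatorname{Ent}_\mu(f^2)=(n+1)\int_0^1\mathbb E_\rho I(S)\,d\rho. \tag{14}$$

By (10), Lemma 1(c) and (12), we always have $\mathbb E_\rho I(S)\le C\log^2n\;\mathcal D(f)/(n\beta)$. This proves the lower bound when $n$ is below any fixed universal $n_0$. It also shows that the range $\rho<n^{-1/4}$ contributes at most $C\mathcal D(f)/\beta$ to (14). It therefore suffices to prove the following.

**Proposition 3.** *There is a universal $n_0$ such that, for $n\ge n_0$ and $n^{-1/4}\le\rho\le1$,*

$$\mathbb E_\rho I(S)\le\frac{C\log(2/\rho)}{n\beta}\,\mathcal D(f).$$

*Proof.* **Step 1: smoothing the random set.** Put $t=4\tau\log(2/\rho)\ge\tau$ and $K=P_t$. Let $J$ be the largest integer with $\rho2^{-J}\ge8/\sqrt n$. Then $2^J\ge n^{1/4}/16$, so $J\ge2$ if $n_0$ is large. By Lemma 2(b),

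$$K^j(x,y)\le\rho2^{-j}\qquad(1\le j\le J).$$

Define $u_j=\rho^{-1}K^j\mathbf 1_S$ for $0\le j\le J$. For $j\ge1$, the variable $u_j(z)-1$ is a sum of independent centred variables. Each is bounded in absolute value by $2^{-j}$, and their total variance is at most $2^{-j}$. Using $e^s\le1+s+s^2$ for $|s|\le1$, we get

$$\mathbb E\exp\big(2^{j/2}|u_j(z)-1|\big)\le C\qquad(1\le j\le J). \tag{15}$$

Let $\mathbb P^{xy}$ be $\mathbb P_\rho$ conditioned on $x,y\in S$. It is obtained by adding $x$ and $y$ to $S$, which changes $u_j$ by at most $2^{1-j}$. So (15) holds under $\mathbb P^{xy}$ as well as under $\mathbb P_\rho$.

Let $\mathcal G$ be the event that $\frac12\le u_J\le2$ on all of $V$. By (15), $\mathbb P_\rho(\mathcal G^c)\le Cn\exp(-cn^{1/8})$. By (10), Lemma 1(c) and (12), the event $\mathcal G^c$ contributes at most $C\mathcal D(f)/(n\beta)$ to $\mathbb E_\rho I(S)$.

In Steps 2 and 3 we fix $S\in\mathcal G$. Then $|S|=\rho\sum_zu_J(z)\ge\rho n/2$.

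**Step 2: a trace inequality.** Put $\phi=\sum_{j=1}^{J-1}(u_j-1)$, so that $(I-K)\phi=u_1-u_J$. Define

$$Q(h)=\frac1n\sum_{z,w}K(z,w)\Big[1+4u_0(z)+(\phi(z)-\phi(w))^2\Big](h(z)-h(w))^2 .$$

We claim that every $h:V\to\mathbb R$ satisfies

$$\langle h(I-K)h\rangle\le Q(h),\qquad\langle h^2\rangle_S\le12\langle h^2\rangle+Q(h). \tag{16}$$

The first inequality is immediate. For the second, use $h(z)^2\le2h(w)^2+2(h(z)-h(w))^2$ to get

$$\langle h^2\rangle_S\le2\langle u_0h^2\rangle\le4\langle u_1h^2\rangle+\frac4n\sum_{z,w}K(z,w)u_0(z)(h(z)-h(w))^2 .$$

Summation by parts gives

$$\begin{aligned}\langle u_1h^2\rangle&=\langle u_Jh^2\rangle+\frac1{2n}\sum_{z,w}K(z,w)(\phi(z)-\phi(w))\big(h(z)^2-h(w)^2\big)\\&\le3\langle h^2\rangle+\frac1{4n}\sum_{z,w}K(z,w)(\phi(z)-\phi(w))^2(h(z)-h(w))^2 .\end{aligned}$$

In the last line we used $u_J\le2$, and $ab\le\frac12(a^2+b^2)$ with $b=h(z)+h(w)$. This proves (16).

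**Step 3: a log-Sobolev inequality on $S$.** Let $j(z)$ be the least $j\ge0$ with $u_j(z)\ge\frac12$. Then $j(z)\le J$, and $j(z)=0$ exactly when $z\in S$. Define a Markov kernel from $V$ to $S$ by

$$T(z,x)=\frac{K^{j(z)}(z,x)}{\rho\,u_{j(z)}(z)}\qquad(x\in S).$$

For any $g:S\to\mathbb R$, the function $Tg$ extends $g$ to $V$. We claim that if $R\ge1$, $g\ge0$ and $g^2\le R\langle g^2\rangle_S$, then

$$\operatorname{Ent}_S(g^2)\le C(\ell+\log R)\,Q(Tg). \tag{17}$$

Normalize $\langle g^2\rangle_S=1$. If $Q(Tg)\ge\frac12$, then (17) follows from $\operatorname{Ent}_S(g^2)\le\log R$. Otherwise (16) gives $b^2:=\langle(Tg)^2\rangle\ge\frac1{24}$, so $(Tg)^2\le24Rb^2$. Apply (16) to $h=b\,\psi(Tg/b)$. By (4) and (5),

$$\operatorname{Ent}_S(g^2)\le\langle h^2\rangle_S\le12\operatorname{Ent}\big((Tg)^2\big)+C\log(2R)\,Q(Tg).$$

Lemma 2(a) and the first part of (16) now give (17).

We have $T(z,x)\le2\rho^{-1}K^{j(z)}(z,x)$. We also have $u_0(z)T(z,x)\le\rho^{-1}K^{j(z)}(z,x)$, because the left side vanishes for $z\notin S$ and equals $\rho^{-1}\mathbf 1_{z=x}$ for $z\in S$. By Jensen's inequality,

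$$Q(Tg)\le\sum_{x,y\in S}W_S(x,y)(g(x)-g(y))^2, \tag{18}$$

where

$$W_S(x,y)=\frac{12}{n\rho^2}\sum_{z,w}\Big[1+(\phi(z)-\phi(w))^2\Big]K^{j(z)}(x,z)\,K(z,w)\,K^{j(w)}(w,y).$$

**Step 4: the size of the weights.** Fix $x\ne y$. All norms in this step and the next are under $\mathbb P^{xy}$.

By (15), $\|u_j(z)-1\|_8\le C2^{-j/2}$, so $\|\phi(z)\|_8\le C$. If $j(z)=i\ge2$, then $|u_{i-1}(z)-1|>\frac12$. So (15) also gives $\mathbb P^{xy}(\mathcal G,\ j(z)=i)\le C2^{-8i}$, and this bound is trivial for $i\le1$. By Hölder's inequality,

$$\Big\|\big[1+(\phi(z)-\phi(w))^2\big]\mathbf 1_{\mathcal G,\ j(z)=i,\ j(w)=j}\Big\|_2\le C2^{-i-j}.$$

Summing over $i,j,z,w$ gives

$$\|\mathbf 1_{\mathcal G}W_S(x,y)\|_2\le\frac C{n\rho^2}\sum_{i,j\ge0}2^{-i-j}K^{i+j+1}(x,y). \tag{19}$$

**Step 5: return to the particle system.** For each colour $i$ with $\bar p(i)>0$, apply (17) and (18) to $g(x)=\sqrt{p_x(i)}$ with $R=1/\bar p(i)$. Then use (8). For $S\in\mathcal G$ this gives

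$$I(S)\le C\sum_{x,y\in S}W_S(x,y)\,\mu\Big[\big(\ell+\log R_S(\omega,x)\big)(f(\omega)-f(\omega^{xy}))^2\Big],$$

where $R_S(\omega,x)=|S|/|\{z\in S:\omega_z=\omega_x\}|$.

Fix $\omega,x,y$ with $\omega_x=i\ne\omega_y$; all other terms vanish. Under $\mathbb P^{xy}$,

$$R_S(\omega,x)=1+\frac{1+X'}{1+X},$$

with independent $X\sim\mathrm{Bin}(\kappa_i-1,\rho)$ and $X'\sim\mathrm{Bin}(n-\kappa_i-1,\rho)$. Since $\mathbb E(1+X)^{-1}\le1/(\rho\kappa_i)$ and $\rho n\ge1$, the mean of $R_S$ is at most $3n/k$. Thus $\mathbb P^{xy}(\log R_S>\ell+s)\le3e^{-s}$, and so $\|\ell+\log R_S\|_2\le C\ell$.

The event $\{x,y\in S\}$ has probability $\rho^2$. Cauchy–Schwarz, (19) and Lemma 1(b) give

$$\mathbb E_\rho[\mathbf 1_{\mathcal G}I(S)]\le\frac{C\ell}n\sum_{i,j\ge0}2^{-i-j}\sum_{x,y}P_{(i+j+1)t}(x,y)\Delta_f(x,y)\le\frac{C\ell t}n\,\mathcal D(f).$$

Finally, $\ell t=4\log(2/\rho)/\beta$. ∎

## 5. The upper bound in Theorem A

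By merging colours we may take $\kappa=(k,n-k)$, and view configurations as $k$-subsets $\eta$ of $V$. Fix $A$ with $1\le|A|\le n/2$ and put $R=n/\max(|A|,k)$. We must show that $\alpha_\kappa\le C\lambda(A)/\log R$. By (1) and (12), $\alpha_\kappa\le\lambda(A)$. So we may assume that $R$ exceeds a large universal constant.

**A flat test function.** Let $g\ge0$ attain $\lambda(A)$. For $j\in\mathbb Z$ put

$$A_j=\{g>2^j\},\qquad h_j=\min\big((2^{1-j}g-1)_+,1\big),\qquad M=\sum_j4^j|A_j| .$$

Then

$$\sum_j4^jn\mathcal E(h_j)\le4n\mathcal E(g)=4\lambda(A)\sum_xg(x)^2\le16\lambda(A)M .$$

The indices with $|A_{j-1}|>16|A_j|$ contribute at most $M/4$ to $M$. So there is an index $j$ for which $B=A_j$, $B'=A_{j-1}$ and $h=h_j$ satisfy

$$B\ne\emptyset,\qquad\mathbf 1_B\le h\le\mathbf 1_{B'},\qquad|B'|\le16|B|,\qquad n\mathcal E(h)\le22\lambda(A)|B| .$$

**A test measure.** Put $s=\min(k,|B|)$ and choose $\theta\in(0,\pi/2]$ with $\sin^2\theta=s/|B|$. Let the random set $\xi\subset B'$ contain each $x$ independently with probability $\sin^2(\theta h(x))$. If $|\xi|\ge k$, let $\eta$ be a uniform $k$-subset of $\xi$. Otherwise let $\eta$ be a uniform $k$-set containing $\xi$. Write the law of $\eta$ as $\nu=f^2\mu$, with $f\ge0$.

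The value of $\mathsf H$ between the law of $\xi$ and its image under the swap of $x$ and $y$ is $2\sin^2(\theta h(x)-\theta h(y))$. The kernel from $\xi$ to $\eta$ commutes with swaps, so $\Delta_f(x,y)\le2\theta^2(h(x)-h(y))^2$. Hence

$$\mathcal D(f)\le\theta^2n\mathcal E(h)\le Cs\lambda(A).$$

Let $E=\{|\eta\cap B'|\ge s\}$. The variable $|\xi\cap B|$ is binomial with integer mean $s$, so $s$ is a median [KB]. Therefore $\nu(E)\ge\frac12$. On the other hand,

$$\mu(E)\le\binom{|B'|}s\Big(\frac kn\Big)^s\le\Big(\frac{16e|B|k}{sn}\Big)^s\le\Big(\frac{16e}R\Big)^s .$$

For large $R$ it follows that

$$\operatorname{Ent}_\mu(f^2)\ge\nu(E)\log\frac1{\mu(E)}-\log2\ge\frac s4\log R .$$

This completes the proof of Theorem A. ∎

## 6. The sharp constant on tori and boxes

By (1), Theorem B only requires a lower bound on $\alpha_{\rm IP}$. From now on all colours are distinct, and we call them labels.

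### Gaining the factor two

Use the notation of Section 2, with $|S|=m\ge2$. For distinct $x,y\in S$, let $p_{xy}$ be the conditional law of $(\omega_x,\omega_y)$, and put

$$q_{xy}(i,j)=\frac m{m-1}\,p_x(i)p_y(j)\mathbf 1_{i\ne j},\qquad\varepsilon_S(x,y)=\mathbb E_\nu\mathsf H(p_{xy},q_{xy}).$$

Let $\varepsilon(S)$ be the average of $\varepsilon_S(x,y)$ over distinct $x,y\in S$. Let $\varepsilon_m$ be the average of $\varepsilon(S)$ over sets of size $m$.

Part (b) of the next lemma is a version for permutations of the pinning lemma of [Mo, RT]. Its error is relative to the entropy, with no additive term.

**Lemma 4.**

(a) *For $0<\delta\le2$ and $N\ge1$,*

$$(2-\delta/2)\,\mathbb E_\nu\min\big(\mathsf H(p_x,p_y),\delta\big)\le(1+N^{-1})\Delta_f(x,y)+4(1+N)\,\varepsilon_S(x,y).$$

(b) *$\varepsilon_m\le I_{m-1}-I_m+8I_m/m$.*

*Proof.* (a) Put $h=\mathsf H(p_x,p_y)\in[0,2]$. The measures $p_x\otimes p_y$ and $p_y\otimes p_x$ agree on the diagonal. Hence

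$$\mathsf H(q_{xy},q_{yx})\ge\mathsf H(p_x\otimes p_y,\,p_y\otimes p_x)=2h-h^2/2\ge(2-\delta/2)\min(h,\delta).$$

By the triangle inequality and symmetry,

$$\sqrt{\mathsf H(q_{xy},q_{yx})}\le\sqrt{\mathsf H(p_{xy},p_{yx})}+2\sqrt{\mathsf H(p_{xy},q_{xy})}.$$

Projecting $\nu$ and $\nu^{xy}$ onto $(\omega|_{V\setminus S},\omega_x,\omega_y)$ shows that $\mathbb E_\nu\mathsf H(p_{xy},p_{yx})\le\Delta_f(x,y)$. Now square, use $(a+b)^2\le(1+N^{-1})a^2+(1+N)b^2$, and take expectations.

(b) Here $\bar p$ is uniform on the $m$ remaining labels. Let $\bar p_2$ be uniform on ordered pairs of distinct remaining labels, and let $|q_{xy}|$ be the total mass of $q_{xy}$. The inequality $(\sqrt a-\sqrt b)^2\le a\log(a/b)-a+b$ gives

$$\mathsf H(p_{xy},q_{xy})\le\mathrm{KL}(p_{xy}\|\bar p_2)-\mathrm{KL}(p_x\|\bar p)-\mathrm{KL}(p_y\|\bar p)+|q_{xy}|-1 .$$

Average over $S$, $x$, $y$ and $\nu$. By the chain rule the first term averages to $I_m+I_{m-1}$. Each of the next two relative entropies averages to $I_m$.

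For the mass term, note that $\sum_{x\in S}p_x(i)=1$ for every remaining label $i$. Therefore

$$\frac1{m(m-1)}\sum_{x\ne y}|q_{xy}|-1=\frac{\sum_x\|p_x\|_2^2-1}{(m-1)^2}=\frac{\sum_x\|p_x-\bar p\|_2^2}{(m-1)^2}.$$

By Pinsker's inequality, the average of this is at most $2mI_m/(m-1)^2\le8I_m/m$. ∎

### The one-particle input

Put $\gamma_N=1-\cos(2\pi/N)$. The theorem of [FI] states that, for $N\ge4$ and $g:\mathbb Z_N\to\mathbb R$,

$$\operatorname{Ent}(g^2)\le\gamma_N^{-1}\operatorname{avg}_a\,(g(a+1)-g(a))^2. \tag{20}$$

Below we need only even $N$, the case due to [CS]. Folding a cycle of length $2m$ shows that a path with $m\ge2$ vertices has log-Sobolev constant at least $\gamma_{2m}$.

Lemma 4(a) gains a factor close to $2$ only for small distances. We therefore need a truncated form of (20). Let $\mathbf e_1,\dots,\mathbf e_d$ be the coordinate vectors.

**Lemma 5.** *Let $N\ge4$ and $\delta=N\gamma_N\log N$. For probability vectors $(p_a)$ indexed by $a\in\mathbb Z_{N^2}^d$,*

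$$\sum_i\operatorname{Ent}\big(a\mapsto p_a(i)\big)\le\frac1{\gamma_N}\sum_{j=1}^d\operatorname{avg}_a\Big[\min\big(\mathsf H(p_a,p_{a+N\mathbf e_j}),\delta\big)+\mathsf H(p_a,p_{a+\mathbf e_j})\Big].$$

*Proof.* By tensorization of entropy we may assume $d=1$. Split the entropy by conditioning on the residue of $a$ modulo $N$.

Each residue class is an $N$-cycle under $a\mapsto a+N$. By (20), the entropy on a class, summed over $i$, is at most $\gamma_N^{-1}$ times the class average of $\mathsf H(p_a,p_{a+N})$. It is also at most $\log N$, since it is the mutual information between a uniform point $a$ of the class and a sample from $p_a$.

If no term $\mathsf H(p_a,p_{a+N})$ in the class exceeds $\delta$, truncation changes nothing. If one does, the truncated bound is still at least $\delta/(N\gamma_N)=\log N$. This gives the first term.

The class averages of $(p_a)$ form a family indexed by $\mathbb Z_N$. By (20) and the convexity of $\mathsf H$, their entropy, summed over $i$, is at most $\gamma_N^{-1}\operatorname{avg}_a\mathsf H(p_a,p_{a+1})$. ∎

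### Proof of Theorem B

Fix an even $N\ge4$ so large that $\delta=N\gamma_N\log N\le2$. Note that $\delta=O(\log N/N)$. We let $L\to\infty$ first and $N\to\infty$ afterwards. Constants $C$ may now depend on $d$, and constants $C_N,c_N$ on $d$ and $N$. All estimates are uniform in $f$.

**Step 1: blocks.** Put $\Lambda=L$ for the torus and $\Lambda=2L$ for the box. In both cases $\lambda/2=\gamma_\Lambda\sim2\pi^2/\Lambda^2$.

Map $\mathbb Z_\Lambda^d$ onto $V$. For the torus use the identity. For the box, identify $x$ with $2L-1-x$ in each coordinate. Pull $\Delta_f$ back to $\mathbb Z_\Lambda^d$ by this map, and put

$$E_j=\operatorname{avg}_{x\in\mathbb Z_\Lambda^d}\Delta_f(x,x+\mathbf e_j),\qquad E=\sum_{j=1}^dE_j=\frac2n\,\mathcal D(f).$$

Cut $\mathbb Z_\Lambda$ into $N^2$ consecutive arcs, with cut points within distance $1$ of the multiples of $\Lambda/N^2$. For the box, cut $\{0,\dots,L-1\}$ into $N^2/2$ such arcs and reflect them.

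Products of arcs give cells indexed by $a\in\mathbb Z_{N^2}^d$. Each cell maps bijectively onto a *block* $V_a\subset V$. The distinct blocks partition $V$, and each occurs equally often in the list $(V_a)$. Let $\Delta_{ab}$ be the average of $\Delta_f$ over $V_a\times V_b$. We claim that, for large $L$,

$$\sum_j\operatorname{avg}_a\Delta_{a,a+\mathbf e_j}\le\frac{C\Lambda^2}{N^4}E,\qquad\sum_j\operatorname{avg}_a\Delta_{a,a+N\mathbf e_j}\le\Big(1+\frac CN\Big)\frac{\Lambda^2}{N^2}E. \tag{21}$$

By Lemma 1(a) and Minkowski's inequality, for $v\in\mathbb Z^d$,

$$\big(\operatorname{avg}_x\Delta_f(x,x+v)\big)^{1/2}\le\sum_j|v_j|\sqrt{E_j}. \tag{22}$$

Choose $a$ uniformly, and then choose $x$ and $y$ uniformly in the two cells concerned. Each value of $x$ has probability $(1+o(1))\Lambda^{-d}$. Each pair $(x,y)$ has probability at most $2\Lambda^{-d}(\Lambda/N^2)^{-d}$.

For neighbouring cells, $\|y-x\|_\infty\le3\Lambda/N^2$. Summing (22) over these displacements gives the first bound in (21).

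For the second bound, put $x'=x+\lfloor\Lambda/N\rfloor\mathbf e_j$. Then $\|y-x'\|_\infty\le3\Lambda/N^2$, so in the same way $\mathbb E\Delta_f(x',y)\le C\Lambda^2N^{-4}E$. By (22), $\mathbb E\Delta_f(x,x')\le(1+o(1))\Lambda^2N^{-2}E_j$. Finally, Lemma 1(a) gives

$$\Delta_f(x,y)\le(1+N^{-1})\Delta_f(x,x')+(1+N)\Delta_f(x',y).$$

This proves (21).

**Step 2: entropy inside the blocks.** Let $\Gamma$ be the group of permutations of $V$ that preserve every block. Define $\bar f>0$ by $\bar f(\omega)^2=\operatorname{avg}_{\sigma\in\Gamma}f(\omega\circ\sigma)^2$.

Given the set of labels in each block, $\mu$ is a product of uniform arrangements, one for each block. A block is a product of paths with $(1+o(1))\Lambda/N^2$ vertices each. Its one-particle log-Sobolev constant is therefore at least $cN^4/\Lambda^2$. By (2) and tensorization,

$$\operatorname{Ent}_\mu(f^2)\le\operatorname{Ent}_\mu(\bar f^2)+C\Lambda^2N^{-4}\,\mathcal D(f). \tag{23}$$

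By convexity, $\Delta_{\bar f}(x,y)\le\operatorname{avg}_{\sigma\in\Gamma}\Delta_f(\sigma x,\sigma y)$. Hence

$$\Sigma(\bar f)\le\Sigma(f),\qquad\Delta_{\bar f}(x,y)\le\Delta_{ab}\quad(x\in V_a,\ y\in V_b,\ V_a\ne V_b). \tag{24}$$

For the rest of the proof, $\nu$, $p_x$, $I$ and $\varepsilon$ refer to $\bar f$.

**Step 3: balanced sets.** Let $B$ be the number of distinct blocks. Call $S$ *balanced* if every block contains between $(1-N^{-1})|S|/B$ and $(1+N^{-1})|S|/B$ points of $S$.

Fix a balanced $S$ with $|S|\ge\sqrt n$. Since $\nu$ is $\Gamma$-invariant, $p_x$ takes a single value $p_a$ for all $x\in S\cap V_a$. The average $\bar p$ minimizes $q\mapsto\sum_{x\in S}\mathrm{KL}(p_x\|q)$. Taking $q=\operatorname{avg}_ap_a$ gives

$$I(S)\le(1+N^{-1})\,\mathbb E_\nu\sum_i\operatorname{Ent}\big(a\mapsto p_a(i)\big).$$

Apply Lemma 5. Terms $\mathsf H(p_a,p_b)$ with $V_a=V_b$ vanish. For the others, (9) and (24) give $\mathbb E_\nu\mathsf H(p_a,p_b)\le\Delta_{ab}$.

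For the truncated terms, average Lemma 4(a) over $x\in S\cap V_a$ and $y\in S\cap V_b$. These pairs make up a fraction at least $c_N$ of all pairs in $S$. Therefore

$$\mathbb E_\nu\min\big(\mathsf H(p_a,p_b),\delta\big)\le\frac{1+N^{-1}}{2-\delta/2}\,\Delta_{ab}+C_N\,\varepsilon(S).$$

Now insert (21), together with $E=2\mathcal D(f)/n$ and $\gamma_N^{-1}=(1+O(N^{-2}))N^2/(2\pi^2)$. We obtain

$$I(S)\le\Big(1+\frac{C\log N}N\Big)\frac{\Lambda^2}{2\pi^2}\,\frac{\mathcal D(f)}n+C_N\,\varepsilon(S). \tag{25}$$

**Step 4: summation.** Write $\mathcal H=\operatorname{Ent}_\mu(\bar f^2)=\sum_mI_m$. Choose an integer $m_0\in[\sqrt n,2\sqrt n]$ with $I_{m_0}\le Cn^{-1/2}\mathcal H$. The bound in Lemma 4(b) telescopes:

$$\sum_{m>m_0}\varepsilon_m\le I_{m_0}+\frac8{m_0}\mathcal H\le Cn^{-1/2}\mathcal H .$$

By (10), (24) and Lemma 1(c), the sizes $m\le m_0$ contribute to $\mathcal H$ at most

$$Cn^{-1/2}\log^2n\;\lambda^{-1}\mathcal D(f)=o(\Lambda^2)\,\mathcal D(f).$$

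For $m>m_0$, Hoeffding's inequality for sampling without replacement shows that a uniform $m$-set is unbalanced with probability at most $C_Ne^{-c_N\sqrt n}$. By the same three estimates, unbalanced sets also contribute $o(\Lambda^2)\mathcal D(f)$ in total.

Summing (25) over the remaining terms of (7) gives

$$\mathcal H\le\Big(1+\frac{C\log N}N+o(1)\Big)\frac{\Lambda^2}{2\pi^2}\,\mathcal D(f)+C_Nn^{-1/2}\mathcal H .$$

Absorb the last term into the left side and use (23). This yields

$$\limsup_{L\to\infty}\frac\lambda{2\alpha_{\rm IP}}\le1+\frac{C\log N}N .$$

Letting $N\to\infty$ proves Theorem B. ∎

## 7. Proof of Corollary C

**Upper bound.** Consider a reversible chain with log-Sobolev constant $a$ and spectral gap $\lambda'$, started at a state of stationary mass $\mu_0\le1/e$. By [DS, Theorem 3.7], for $s>0$ its $L^2$ distance to equilibrium is at most $e^{1-s}$ at time

$$\frac1{4a}\log\log\frac1{\mu_0}+\frac s{\lambda'} .$$

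Here $\log\log n!\sim\log n$, and $\lambda'\ge2a\sim\lambda$ by Theorem B. Take $s=\sqrt{\log n}$.

**Lower bound.** This is the standard eigenfunction argument; compare [W]. The function $\varphi(x)=\cos(2\pi(x_1+\frac12)/\Lambda)$ satisfies $\mathcal L\varphi=\lambda\varphi$. Let $\eta_t$ be the set of positions at time $t$ of the labels that started in $\{\varphi>0\}$, and put $Z_t=\sum_{x\in\eta_t}\varphi(x)$. Then $\mathbb EZ_t\ge cne^{-\lambda t}$, while the equilibrium mean is $0$.

The occupation variables of symmetric exclusion from a deterministic start are pairwise negatively correlated [Li, Chapter VIII, Proposition 1.7]. Treating $\varphi_+$ and $\varphi_-$ separately gives $\operatorname{Var}Z_t\le n$ for all $t$, and hence also at equilibrium.

At time $(1-\epsilon)t_*$ the two means differ by at least $cn^{(1+\epsilon)/2}$. By Chebyshev's inequality, the total variation distance tends to $1$. ∎

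## 8. Limits of the results

**The constant in (2) cannot exceed $1/2$.** On the complete graph with unit rates, $\alpha=(n-2)/\log(n-1)$ for $n\ge3$ by [DS]. A point mass shows that $\alpha_{\rm IP}\le\binom n2/\log n!\sim\alpha/2$. The same factor was noted in [BC] for their entropy constant. So the exact log-Sobolev analogue of Aldous' identity is false. We do not know whether (2) holds with $c'=1/2$.

**The error term in Theorem B cannot be dropped for all $L\ge4$.** Take two particles on the $4$-cycle. Let $v$ equal $3,-1,-1,-1$ on the four adjacent pairs, and $0$ on the two opposite pairs. Then $v$ is an eigenfunction with eigenvalue $\lambda=2$, and $\mu(v^3)>0$. Since

$$\operatorname{Ent}_\mu\big((1+\epsilon v)^2\big)=2\epsilon^2\mu(v^2)+\tfrac23\epsilon^3\mu(v^3)+O(\epsilon^4),$$

we get $\alpha_{(2,2)}<\lambda/2$. We do not know whether $\alpha_{\rm IP}=\lambda/2$ holds exactly for all large $L$.
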